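# Versal deformations and projective varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Fix an algebraically closed field $k$, of any characteristic. An *isolated singularity* of dimension $n\ge 1$ is a ring $B_0=\widehat{\mathcal O}_{X,x}$, where $X$ is a $k$-scheme of finite type and pure dimension $n$, and $x$ is a closed point with smooth complement. Let $A$ be a complete noetherian local ring with residue field $k$, possibly of mixed characteristic, and put $S=\operatorname{Spec}A$. A *deformation* of $B_0$ over $A$ is a flat complete noetherian local $A$-algebra $B$ with an isomorphism $B\otimes_Ak\simeq B_0$.

A *compactification* of $B_0$ is a projective $k$-scheme $Y$, with a closed point $y$ and an isomorphism $\widehat{\mathcal O}_{Y,y}\simeq B_0$, such that $Y-\{y\}$ is smooth of dimension $n$. A flat deformation of $Y$ induces a deformation of $B_0$ by completion at $y$. In the other direction there are obstructions in $H^2(Y,T_Y)$.

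**0.2. Question.** *Does every isolated singularity $B_0$ have a compactification $Y$ such that every deformation of $B_0$ is induced by a projective deformation of $Y$?*

Equivalently, one asks whether the versal deformation of $B_0$ extends to a projective family with no other singularity. This is the strong form of the globalization hypothesis used by Wahl [W] in his study of smoothings of normal surface singularities; see also the survey [G]. The answer is known to be positive for:

- curves, for which the obstruction group vanishes;
- complete intersections, where one adds general terms of high degree to the equations, as Brieskorn [B] does for complex hypersurfaces and Orgogozo [O] does for regular schemes over a complete discrete valuation ring;
- certain cones and quasi-homogeneous singularities, compactified in a weighted projective space (Pinkham [P], Wahl [W]).

**0.3.** For arbitrary isolated singularities there are two weaker results. Elkik [E] proved that the versal deformation is algebraizable, as an affine family. Looijenga [L, Appendix] proved that, over $\mathbf C$, any one smoothing extends to a projective family; his compactification is built from the smoothing and depends on it.

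The base of the versal deformation can be singular, reducible and non-reduced. Resolution of singularities does not provide a simultaneous resolution at infinity over such a base. As far as we know, 0.2 has remained open even for normal surface singularities over $\mathbf C$. We prove the following.

**0.4. Theorem.** *Let $B$ be a deformation over $A$ of an isolated singularity of dimension $n\le3$. There are a flat projective $S$-scheme $\mathcal Y$ and a closed point $y$ of its special fibre $Y$ such that $Y-\{y\}$ is smooth of dimension $n$ and $\widehat{\mathcal O}_{\mathcal Y,y}$ is $A$-isomorphic to $B$.*

The singularity need not be normal, Cohen–Macaulay or smoothable.

**0.5. Corollary.** *Question 0.2 has a positive answer for surfaces and threefolds. One and the same $Y$ works for all $A$, in equal or mixed characteristic.*

In particular, all the smoothings of $B_0$, whatever their components, are induced by smoothings of a single projective scheme. Likewise, $B_0$ lifts to characteristic zero if and only if this scheme does.

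**0.6.** In §1 we project the family to an affine space of dimension $n+2$ and describe it by a homomorphism $\varphi$ of modules. The nonlinear part of the deformation is carried by modules finite over $A$ and, if $n=3$, by the double curve of the projection. These data extend to projective space. The map $\varphi$ then varies in a linear system, and can be replaced by a general member with the same jet. The required approximation statement is proved in §2 and applied in §3.

We do not settle 0.2 for $n\ge4$. The double locus then has dimension at least two, and the argument of 2.5 no longer applies.

**0.7. Sources.** The combination of sufficiency of jets with a dimension count on forms of prescribed jet is the method of [B] and [O, §2]. Lemma 2.2 is a variant of theorems of Hironaka [Hi] and Elkik [E]. Lemma 1.4 is a relative form of an argument of Horrocks [Ho]. Presenting subschemes of codimension two by syzygy sheaves is familiar from liaison [R]. General projections were applied to deformations of surface singularities by de Jong and van Straten [JS].

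## 1. Projections and syzygies

### 1.1. Notation

A *germ* is a nonzero quotient $C$ of a power series ring over $A$. Its *punctured fibre* is $\operatorname{Spec}(C\otimes_Ak)$ minus the closed point. A proper ideal $\mathfrak a\subset C$ is *cofinite* if $C/\mathfrak a$ is finite over $A$, that is, if $V(\mathfrak a)$ misses the punctured fibre. A property holds *near the punctured fibre* if it holds on an open set containing it, that is, outside some such $V(\mathfrak a)$. A finite $C$-module vanishes near the punctured fibre if and only if it is finite over $A$.

For an integer $N\ge1$, put
$$P=\mathbf P^N_S,\qquad o=(1:0:\dots:0)\in P_k,\qquad P^*=P_k-\{o\},\qquad R=\widehat{\mathcal O}_{P,o}=A[[z_1,\dots,z_N]].$$
The pull-back to $R$ of a coherent sheaf $\mathcal M$ on $P$ is written $\mathcal M_R$. We trivialize $\mathcal O(1)_R$ by $z_0$.

The closed subschemes of $P$ whose special fibre has support $\{o\}$ are finite over $S$. They are exactly the schemes $\Sigma=\operatorname{Spec}R/\mathfrak a$ with $\mathfrak a$ cofinite. We also write $\mathfrak a$ for the ideal of $\Sigma$ in $A[z]$. We shall use *formal gluing* [SP] in the following form: a finite scheme over $P-\Sigma$ and a finite $R$-algebra, together with an isomorphism between them over $\operatorname{Spec}R-\Sigma$, come from a finite scheme over $P$.

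Finally, $\widehat\Omega_C$ is the finite $C$-module of continuous differentials over $A$. If $C$ is finite over $R$, it is the quotient of $\Omega_{C/A}$ by the submodule generated by the image of $\ker(\Omega_{R/A}\to\widehat\Omega_R)$. Its restriction above an open subset $U$ of $\operatorname{Spec}R$ therefore depends only on the algebra $C|_U$.

In the rest of this section $B$ is as in 0.4 and $N=n+2$.

**1.2. Lemma (local form of a projection).** *There is a finite $A$-homomorphism $R\to B$ with the following property. Let $O$ be the strict henselization of $R$ at a point of its punctured fibre. Then $B\otimes_RO$ is one of the algebras*
$$0,\qquad O/(t_1,t_2),\qquad O/(t_1,t_2)\times O/(t_3,t_4),$$
*where the $t_i$ form a regular sequence. The third case occurs only if $n=3$, and only at finitely many points. At these points $t_1,\dots,t_4$ is a regular system of parameters of $O\otimes_Ak$.*

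We call them the *double points*. They are the generic points of a curve in $\operatorname{Spec}(R\otimes_Ak)$.

*Proof.* Take $X$ affine, embedded in an affine space. The polynomials of degree at most $4$ vanishing at $x$ take arbitrary values at any three other points, and arbitrary $1$-jets at any two other points. Let $\pi:X\to\mathbf A^N_k$ be given by $N$ general such polynomials. Counting conditions gives the following bounds, a negative bound meaning that the set is empty.

- The points of $X-\{x\}$ mapped to the origin form a set of dimension at most $n-N=-2$.
- Those where $d\pi$ is not injective form a set of dimension at most $n-3$.
- The pairs of distinct points with the same image form a set of dimension at most $2n-N=n-2$.
- The triples of distinct points with the same image form a set of dimension at most $3n-2N=n-4$.

If $n=3$, failure of the two tangent spaces to span $k^5$ is a further condition of codimension $2$ on a pair, so it does not occur.

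Remove finitely many points from $X-\{x\}$. Then $\pi$ is unramified outside $x$. It is injective if $n\le2$, and has at worst two transversal branches if $n=3$.

As $\pi$ is quasi-finite at $x$, the ring $B_0$ is finite over $R_0=k[[z]]$, and its spectrum is open and closed in $X\times_{\mathbf A^N}\operatorname{Spec}R_0$. Lifting the coordinates of $\pi$ to $B$ gives a finite homomorphism $R\to B$.

The algebra $B\otimes_RO$ is finite and unramified over $O$, so it is a product of at most two quotients of $O$. Modulo $\mathfrak m_A$ it has the stated form, because the branches are smooth and transversal and $\operatorname{Spec}R_0\to\mathbf A^N_k$ is a regular morphism. Since $O$ and $B\otimes_RO$ are flat over $A$, the equations of each branch lift to generators of its ideal, and the lifts form a regular sequence. The double points have height $4$ in $R_0$ and are the non-closed points of the support of $B_0/R_0\cdot1$. There are thus finitely many of them. ∎

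### 1.3. A presentation of $B$

Choose $m\in B$ generating $B/R\cdot1$ at every double point. This is possible because the module is cyclic at these points and $k$ is infinite. If there is no double point, take $m=0$. Let $J\subset R$ be the annihilator of the class of $m$ in $B/R\cdot1$. In the notation of 1.2, we have $JO=(t_1,\dots,t_4)$ at a double point and $JO=O$ elsewhere. The map $(1,m):R^2\to B$ is surjective near the punctured fibre.

Since $B$ is flat over $A$ and $R_0$ is regular, $B$ has a finite resolution $L_\bullet$ by finite free $R$-modules. Lift $(1,m)$ to a map $R^2\to L_0$, and put
$$G=\ker(L_1\oplus R^2\to L_0),\qquad D=\ker(L_2^\vee\to L_3^\vee),\qquad E=D^\vee .$$
The transpose of $L_1^\vee\to D$ is a map $E\to L_1$ whose composite with $L_1\to L_0$ is zero. It gives $\varphi:E\to G$, and a complex
$$0\longrightarrow E\xrightarrow{\ \varphi\ }G\longrightarrow R^2\xrightarrow{(1,m)}B\longrightarrow0. \tag{1.3.1}$$

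Near the punctured fibre $B$ has projective dimension at most $2$, by 1.2. There $\ker(L_1\to L_0)$ is locally free and equal to $E$, and (1.3.1) is a locally free resolution.

Let $\beta:G\to R$ be the second coordinate of $G\to R^2$. Its image is $J$, and $\beta\varphi=0$.

Call an $R$-module *extended* if it is isomorphic to $\mathcal M_R$ for a coherent sheaf $\mathcal M$ on $P$ which is locally free at the points of $P^*$. Call it *stably extended* if its direct sum with a finite free module is extended.

**1.4. Lemma.** *Let $F^0\to F^1\to\dots\to F^b$ be a complex of finite free $R$-modules whose cohomology in positive degrees is finite over $A$. Then $\ker(F^0\to F^1)$ is stably extended. In particular, $E$ and $G$ are stably extended.*

*Proof.* Let $Z^i$ and $I^i$ be the modules of cocycles and coboundaries. We show by descending induction that $Z^i$ is stably extended, starting from $Z^b=F^b$.

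Let $i\ge1$ and suppose that $Z^i\oplus R^e=\mathcal Z_R$. The module $Z^i/I^i$ is killed by a cofinite ideal. It may therefore be regarded as a quotient sheaf of $\mathcal Z$, with support disjoint from $P^*$. The kernel $\mathcal I$ is locally free along $P^*$, and $\mathcal I_R=I^i\oplus R^e$.

Choose a surjection $\mathcal V\to\mathcal I$ with $\mathcal V$ a vector bundle. Its kernel $\mathcal Z'$ is locally free along $P^*$. Schanuel's lemma gives
$$Z^{i-1}\oplus\mathcal V_R\simeq\mathcal Z'_R\oplus F^{i-1}\oplus R^e,$$
which completes the induction.

The statement applies to $L_1\oplus R^2\to L_0$, whose cokernel is $B/(R\cdot 1+Rm)$. It also applies to $L_2^\vee\to L_3^\vee\to\cdots$, whose higher cohomology consists of the modules $\operatorname{Ext}^i_R(B,R)$ with $i\ge3$. Hence $G$ and $D$ are stably extended, and so is $D^\vee$. ∎

## 2. Compactification

Let $N,q,n\ge1$ be arbitrary. We let $\mathbf G_m$ act on $P\times_S\mathbf A^q_S$ by scaling the coordinates $a=(a_1,\dots,a_q)$ of the second factor. This section is devoted to the following criterion.

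**2.1. Proposition.** *Let $\Theta\subset P\times_S\mathbf A^q_S$ be a $\mathbf G_m$-stable open subset, and $W\to\Theta$ a finite equivariant morphism. Assume that:*

*(i) the complement of $\Theta$ in $P^*\times\mathbf A^q_k$ has dimension less than $q$;*

*(ii) $W$ is smooth over $S$, of relative dimension $n+q$;*

*(iii) the differential of $W_k\to\Theta_k$ has kernel of dimension at most $1$ everywhere, and is injective on a dense open subset.*

*Let $B$ be a germ, finite over $R$, such that the fibres of $\widehat\Omega_B$ have dimension at most $n$ on the punctured fibre. Suppose there is $a^0\in R^q$ such that, near the punctured fibre of $R$, the graph of $a^0$ lies in $\Theta$ and the pull-back of $W$ by this graph is isomorphic to $\operatorname{Spec}B$ over $\operatorname{Spec}R$.*

*Then there are a projective $S$-scheme $\mathcal Y$ and a closed point $y$ such that $\widehat{\mathcal O}_{\mathcal Y,y}$ is $A$-isomorphic to $B$, and $\mathcal Y$ is smooth over $S$, of relative dimension $n$, at every other point of its special fibre.*

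Here $B$ is not assumed flat. The proof, given in 2.4, rests on two lemmas.

**2.2. Lemma (finite determinacy).** *Let $C$ be the completed local ring of an $S$-scheme of finite type $\mathcal C$ at a closed point of the special fibre. Let $\mathfrak a\subset\mathfrak m_C$ be an ideal and $f=(f_1,\dots,f_q)$ a sequence in $\mathfrak m_C$. Assume that, at each point of $V(f)-V(\mathfrak a)$, the scheme $\mathcal C$ is smooth over $S$ and the $df_i$ are linearly independent in the fibre of $\widehat\Omega_C$. Then there is an integer $j$ such that $C/(f-g)$ is $A$-isomorphic to $C/(f)$ for every sequence $g=(g_1,\dots,g_q)$ in $\mathfrak a^j$.*

*Proof.* Locally, $\mathcal C$ is defined in an affine space with coordinates $w_1,\dots,w_M$, centred at the given point, by equations $u=(u_1,\dots,u_p)$. Let $\rho$ be a matrix whose $s$ rows generate the relations among the $u_i$. Lift $f$ and $\mathfrak a$ to $\Lambda=A[[w]]$, and put $K=(u,f)$ and $Q=\Lambda/K$. Consider the complex
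$$Q^M\xrightarrow{\ \delta\ }Q^p\oplus Q^q\xrightarrow{\ \tilde\rho\ }Q^s,$$
where $\delta$ is the Jacobian matrix of $(u,f)$ and $\tilde\rho=(\rho,0)$.

The kernel of $\tilde\rho$ is the dual of $((u)\otimes_\Lambda Q)\oplus Q^q$. Outside $V(\mathfrak a)$, the hypotheses say that differentiation embeds this last module locally as a direct summand of $Q^M$. So the complex is exact outside $V(\mathfrak a)$, and its homology is killed by a power of $\mathfrak a$. By the Artin–Rees lemma there is $c\ge1$ such that $K\cap\mathfrak a^c\subset\mathfrak aK$ and, for all $\nu\ge c$,
$$\operatorname{im}\tilde\rho\cap\mathfrak a^\nu Q^s\subset\tilde\rho(\mathfrak a^{\nu-c}Q^{p+q}),\qquad
\ker\tilde\rho\cap\mathfrak a^\nu Q^{p+q}\subset\delta(\mathfrak a^{\nu-c}Q^M). \tag{2.2.1}$$

We show that $j=2c+1$ works. Lift $g$ to $\mathfrak a^j\subset\Lambda$, and put $F=(u,f-g)$. Let $\bar w$ be the image of $w$ in $Q^M$, so that $F(\bar w)\equiv0\bmod\mathfrak a^j$.

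Suppose that $v\in Q^M$ satisfies
$$v\equiv\bar w\bmod\mathfrak a^{c+1},\qquad F(v)\equiv0\bmod\mathfrak a^\nu,\qquad\nu\ge j .$$
From $\rho(v)u(v)=0$ we get $\tilde\rho F(v)\equiv0\bmod\mathfrak a^{\nu+c+1}$. By the first inclusion in (2.2.1), $F(v)$ is congruent modulo $\mathfrak a^{\nu+1}$ to an element of $\ker\tilde\rho$. By the second, there is $\varepsilon\in\mathfrak a^{\nu-c}Q^M$ with
$$F(v)+\delta\varepsilon\equiv0\bmod\mathfrak a^{\nu+1}.$$
The Jacobian matrix of $F$ at $v$ is congruent to $\delta$ modulo $\mathfrak a^{c+1}$, and $2(\nu-c)\ge\nu+1$. Taylor's formula therefore gives $F(v+\varepsilon)\equiv0\bmod\mathfrak a^{\nu+1}$. Passing to the limit, we obtain $v\equiv\bar w\bmod\mathfrak a^{c+1}$ with $F(v)=0$.

Lift $v$ to a substitution $\sigma$ of $\Lambda$ with $\sigma(w)\equiv w\bmod\mathfrak a^{c+1}$. As $c+1\ge2$, this is an automorphism. The components of $\sigma(F)$ belong to $K$. They differ from those of $(u,f)$ by elements of $K\cap\mathfrak a^{c+1}\subset\mathfrak aK$, so they generate $K$ by Nakayama's lemma. Thus $\sigma$ induces an isomorphism $\Lambda/(F)\simeq Q$. ∎

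A section $h$ of $\mathcal O_P(e)^q$ has a graph in $P\times_S\mathbf A^q_S$ over each standard chart, and these graphs differ by the action of $\mathbf G_m$. So the open subset of $P$ on which $h$ *lies in* $\Theta$ is well defined, and so is the finite scheme $h^*W$ over it.

**2.3. Lemma.** *Let $\Theta$ satisfy (i), let $a^0\in R^q$, and let $\mathfrak b\subset R$ be cofinite. There are $e$ and $h\in H^0(P,\mathcal O(e))^q$ such that $h\equiv a^0\bmod\mathfrak b$ and $h$ lies in $\Theta$ along $P^*$. If $W$ satisfies (ii) and (iii), one can also arrange that $h^*W$ is smooth over $S$, of relative dimension $n$, at all points above $P^*$.*

*Proof.* The element $z_i$ acts on the finite $A$-module $R/\mathfrak b$, nilpotently modulo $\mathfrak m_A$. Hence $\mathfrak b$ contains monic polynomials $p_i\in A[z_i]$, of a common degree $e_0$, with $p_i\equiv z_i^{e_0}\bmod\mathfrak m_A$.

Choose a $q$-tuple $h^0$ of polynomials congruent to $a^0$ modulo $\mathfrak b$, and an integer $e>e_0$ bounding their degrees. Add to each component of $h^0$ an arbitrary sum $\sum c_ip_i$ with $\deg c_i\le e-e_0$. The reductions of the resulting sections form an affine space $H$ over $k$.

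At a closed point of $P^*$, one of $z_1,\dots,z_N$ is nonzero. Since $e>e_0$, the space $H$ maps onto the space of $1$-jets of $\mathcal O(e)^q$ at that point. We show that a general element of $H$ has the required properties, working on one standard chart at a time.

Passing through a given point of $P^*\times\mathbf A^q_k$ imposes $q$ independent conditions on the graph. By (i), a general graph therefore lies in $\Theta$.

Now let $w$ be a closed point of $W_k$ above $P^*$, with tangent space $T$. Let $i\in\{0,1\}$ be the dimension of the kernel of $(dz,da)$ on $T$, and let $\tau$ be the rank of $dz$. Then $k^q/da(\ker dz)$ has dimension $\tau+i-n$. Suppose that $w$ lies on $h^*W$. The equations $a-h(z)$ have independent differentials at $w$ exactly when the induced map
$$T/\ker dz\longrightarrow k^q/da(\ker dz)$$
is surjective. As the derivative of $h$ varies, this map runs through all linear maps. Non-surjectivity is thus impossible or a condition of codimension $n-i+1$.

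By (iii), the points $w$ with given $i$ form a set of dimension at most $n+q-i$. So the bad pairs $(w,h)$ form a set of dimension at most
$$(n+q-i)+\dim H-q-(n-i+1)=\dim H-1 .$$
A general element of $H$ occurs in no bad pair. Any lift of it of the form above is suitable, by (ii) and the Jacobian criterion. ∎

### 2.4. Proof of 2.1

If $B$ is finite over $A$, take $\mathcal Y=\operatorname{Spec}B$. Otherwise choose a cofinite ideal $\mathfrak a\subset R$ such that the hypotheses on $a^0$ and on $\widehat\Omega_B$ hold above $U=\operatorname{Spec}R-V(\mathfrak a)$. Let $\bar B\ne0$ be the image of $B$ in the ring $B(U)$ of its sections over $U$. The kernel of $B\to\bar B$ is finite over $A$.

By Zariski's main theorem, there is a finite $A[z,a]$-algebra $C_1$ whose spectrum agrees with $W$ over $\Theta\cap\{z_0\ne0\}$. The given isomorphism yields a homomorphism $C_1\to B(U)$ sending $a$ to $a^0$. Its image lies in a finite $R$-submodule, so $\mathfrak a^lC_1$ maps into $\bar B$ for some $l\ge1$.

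Let $\mathcal C$ be the spectrum of the subalgebra $A[z,a]\cdot1+\mathfrak a^lC_1$. It is finite over $A[z,a]$, and agrees with $\operatorname{Spec}C_1$ outside $V(\mathfrak a)$. It has exactly one point above $(o,a^0(o))$: its ring maps to $\bar B$, and $\mathfrak a^lC_1$ has square zero in the fibre. Let $C$ be its completed local ring at that point. We have a finite homomorphism
$$C/(a-a^0)\longrightarrow\bar B, \tag{2.4.1}$$
which is an isomorphism above $U$. Its kernel and cokernel are thus finite over $A$.

At the points of $V(a-a^0)-V(\mathfrak a)$, the scheme $\mathcal C$ is smooth of relative dimension $n+q$. The fibres of $\widehat\Omega_{C/(a-a^0)}$ at these points have dimension at most $n$, by 1.1. Hence the $d(a_i-a_i^0)$ are independent there, and 2.2 applies. Let $j$ be the integer it provides, and choose $h$ by 2.3 with $\mathfrak b=\mathfrak a^j$. Then
$$C/(a-h)\simeq C/(a-a^0)$$
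as $A$-algebras.

Compose $R\to C/(a-h)$ with this isomorphism and with (2.4.1). Lifting the images of the $z_i$ from $\bar B$ to $B$, we get a new finite homomorphism $\psi:R\to B$. For this new $R$-algebra structure, both maps
$$C/(a-h)\longrightarrow\bar B\longleftarrow B$$
are $R$-linear. Their kernels and cokernels are finite over $A$, so they are isomorphisms near the punctured fibre.

The scheme $h^*W$ is finite over an open neighbourhood of $P^*$. Near the punctured fibre of $R$, its pull-back is $\operatorname{Spec}C/(a-h)$, hence is $\operatorname{Spec}B$ with the structure $\psi$. Formal gluing gives a finite $P$-scheme $\mathcal Y$ which equals $h^*W$ over a neighbourhood of $P^*$ and satisfies $\mathcal Y\times_P\operatorname{Spec}R=\operatorname{Spec}B$. It is projective over $S$. It has a single point $y$ above $o$, with completed local ring $B$, and it is smooth above $P^*$ by the choice of $h$. ∎

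### 2.5. The double curve

Return to the situation of §1. We claim that, *after composing $R\to B$ with an $A$-automorphism of $R$, there is a closed subscheme $\Gamma\subset P$ whose ideal $\mathcal J$ satisfies $\mathcal J_R=J$, and which is smooth over $S$, of relative dimension $1$, at the points of $\Gamma\cap P^*$.*

If there is no double point, take $\Gamma=\emptyset$. Otherwise $N=5$. Put $B'=R/J$. Its punctured fibre consists of the double points. At these points, by 1.2, $B'$ is flat over $A$ and its special fibre is reduced.

Let $t$ be a general linear form in the $z_i$. Since $k$ is perfect, the residue fields of the double points are finite separable extensions of $k((t))$. So $B'$ is finite over $T=A[[t]]$. Let $T'$ be the localization of $T$ at $\mathfrak m_AT$. By the fibrewise flatness criterion, $B'\otimes_TT'$ is finite étale over $T'$. The residue field of $T'$ is infinite, so this algebra is generated by one element $v$.

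After multiplying $v$ by a suitable element of $T-\mathfrak m_AT$, we may assume that $v\in\mathfrak m_{B'}$ and that its characteristic polynomial $\chi(\xi)$ has all its non-leading coefficients in $\mathfrak m_T$. Through $\xi\mapsto v$, the germ $B'$ is finite over $A[[t,\xi]]$. Near the punctured fibre it is isomorphic to $A[[t,\xi]]/(\chi)$, and $\widehat\Omega_{B'}$ is generated by $dt$.

Apply 2.1 over $\mathbf P^2_S$, with
$$n=q=1,\qquad\Theta=\mathbf P^2_S\times_S\mathbf A^1_S,\qquad W=\mathbf P^2_S\times\{0\},\qquad a^0=\chi .$$
We obtain a projective $S$-scheme $\Gamma$ with completed local ring $B'$ at a point $y$, smooth of relative dimension $1$ at the other points of its special fibre.

Embed $\Gamma$ in a large projective space. The union of the secant lines and the embedded tangent spaces of $\Gamma_k$ has dimension at most $5$, since $B'$ is a quotient of $R$. A general linear projection therefore embeds $\Gamma_k$ in $\mathbf P^5_k$. Any lift of this projection embeds $\Gamma$ in $P$, by properness and Nakayama's lemma. We may assume that $y$ maps to $o$.

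We now have two surjections $p_1,p_2:R\to B'$. Choose $z_i'\in\mathfrak m_R$ with $p_1(z_i')=p_2(z_i)$. These elements span $\mathfrak m_R/(\mathfrak m_R^2+\mathfrak m_AR)$ modulo $\ker p_1$, so they can be corrected by elements of $\ker p_1$ to give a basis. Thus $p_1$ and $p_2$ differ by an automorphism of $R$, which proves the claim.

## 3. Proof of Theorem 0.4

### 3.1. Extension of the presentation

Fix $R\to B$ and $\Gamma$ as in 1.2 and 2.5, with $N=n+2\le5$. Add to (1.3.1) the identity map of a large free module, placed in the positions of $E$ and $G$. By 1.4 we may then assume that $E=\mathcal E_R$ and $G=\mathcal G_R$, where $\mathcal E$ and $\mathcal G$ are locally free along $P^*$, of ranks $r-2$ and $r$, with $r\ge6$. We may twist either sheaf by a power of $\mathcal O(1)$ without changing $E$ or $G$.

We first extend $\beta$. After twisting $\mathcal G$, the sheaf $\mathcal Hom(\mathcal G,\mathcal J)$ is generated by global sections $\beta_1,\dots,\beta_p$. Write $\beta=\sum b_i^0\beta_i$ with $b_i^0\in R$.

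Fix a closed point $z\in P^*$, and consider the $b\in k^p$ for which $\sum b_i\beta_i$ is not surjective at $z$. They form a set of codimension $r$ if $z\notin\Gamma$, and of codimension $r-3$ if $z\in\Gamma$. Since $r>N$ and $r-3>1$, the open set of pairs $(z,b)$ where surjectivity holds satisfies condition (i) of 2.1, with $p$ in place of $q$.

Near the punctured fibre, $G$ is locally free and $\beta$ maps it onto $J$. So the cokernel of
$$\operatorname{End}(G)\longrightarrow\operatorname{Hom}(G,J),\qquad\theta\longmapsto\beta\theta,$$
is killed by a cofinite ideal $\mathfrak b$. Apply the first assertion of 2.3 with the ideal $\mathfrak b^2$, and twist $\mathcal G$ again. We obtain $\bar\beta:\mathcal G\to\mathcal J$, surjective along $P^*$, with
$$\bar\beta_R=\beta(1+\theta),\qquad\theta\in\mathfrak b\operatorname{End}(G).$$
Transporting (1.3.1) by the automorphism $1+\theta$, we may assume that $\bar\beta_R=\beta$. From now on we write $\beta$ for $\bar\beta$.

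Let $\mathcal F=\ker\beta$. After twisting $\mathcal E$, the sheaf $\mathcal Hom(\mathcal E,\mathcal F)$ is generated by global sections $\varphi_1,\dots,\varphi_q$. Put $\varphi_a=\sum a_i\varphi_i$. Since $\beta\varphi=0$, we have
$$\varphi=\varphi_{a^0}\qquad\text{for some }a^0\in R^q .$$

Let $P^\circ\subset P-\{o\}$ be an open neighbourhood of $P^*$ on which $\mathcal E$ and $\mathcal G$ are locally free of the above ranks, $\Gamma$ is smooth of relative dimension $1$, and $\beta$ maps onto $\mathcal J$.

### 3.2. Zeros of a section of $\mathcal F$

The sheaf $\mathcal F$ is not locally free along $\Gamma$. To separate the two branches of $B$ there, we add a Pfaffian to the equations of the zero scheme of a section.

Let $V$ be a noetherian scheme flat over $P^\circ$, and $s$ a section of $\mathcal F_V$. Let $\mathfrak s$ be the ideal generated by the coordinates of $s$ in $\mathcal G_V$. Near a point above $\Gamma$, choose a basis $e_1,\dots,e_r$ of $\mathcal G_V$ such that the $t_i=\beta(e_i)$ with $i\le4$ form a regular sequence and $\beta(e_i)=0$ for $i>4$. We call such a basis *adapted*. Let $\partial$ be the Koszul differential on the exterior algebra on $e_1,\dots,e_4$. We can write
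$$s=\partial\omega+s',\qquad\omega\in\textstyle\bigwedge^2\langle e_1,\dots,e_4\rangle,\quad s'\in\langle e_5,\dots,e_r\rangle .$$

We claim that the ideal $\mathfrak s+(\operatorname{Pf}\omega)$ equals $\mathfrak s$ away from $\Gamma$, and does not depend on the choices. Write $\omega^{(2)}=\operatorname{Pf}(\omega)\,e_1\wedge\dots\wedge e_4$. For $\eta$ of degree $3$ one has
$$\partial(\omega^{(2)})=\partial\omega\wedge\omega,\qquad(\omega+\partial\eta)^{(2)}=\omega^{(2)}-\partial\omega\wedge\eta .$$
These are polynomial identities over $\mathbf Z$, which follow from $2\omega^{(2)}=\omega\wedge\omega$ and the Leibniz rule. The first shows that $t_i\operatorname{Pf}\omega\in\mathfrak s$ for $i\le4$. The second, with the exactness of the Koszul complex, shows independence of $\omega$.

Next consider two adapted bases. A change of $e_1,\dots,e_4$ by $\mathrm{GL}_4$ multiplies the Pfaffian by a unit, so we may assume that both bases give the same $t_i$. Corresponding basis vectors then differ by sections of $\mathcal F_V$. The two coordinate vectors of $s$, read in the first basis, therefore differ by a section of $\mathfrak s\mathcal F_V$. The two forms $\omega$ can thus be taken congruent modulo $\mathfrak s$. This proves the claim.

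We obtain a closed subscheme $Z(s)\subset V$. It is unchanged when $s$ is multiplied by a unit. Its formation commutes with pull-back along any morphism of noetherian flat $P^\circ$-schemes.

Let $\mathbf P(\mathcal E)$ be the bundle of lines $\ell\subset\mathcal E$ over $P^\circ$. Define
$$\overline W=Z(\varphi_a(\ell))\subset\mathbf P(\mathcal E)\times_S\mathbf A^q_S .$$
It is $\mathbf G_m$-stable and proper over $P^\circ\times_S\mathbf A^q_S$. Let $\Theta$ be the open set over which its fibres are finite of length at most $2$ and $\overline W$ is smooth over $S$ of relative dimension $n+q$. Let $W\to\Theta$ be the restriction; it is finite and equivariant.

**3.3. Lemma.** *The scheme $\overline W$ is smooth over $S$, of relative dimension $n+q$, at each of its points $(z,\ell,a)$ such that $z\notin\Gamma$ or $\varphi_a(\ell)$ is nonzero in the fibre of $\mathcal F$. The morphism $W\to\Theta$ satisfies (i), (ii) and (iii) of 2.1.*

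*Proof.* Away from $\Gamma$, the sheaf $\mathcal F$ is locally free of rank $r-1$, and $a\mapsto\varphi_a(\ell)$ is surjective. So $\overline W$ is there a vector bundle over $\mathbf P(\mathcal E)$, of relative dimension over $S$ equal to
$$N+(r-3)+q-(r-1)=n+q .$$
Its fibre over $(z,a)$ is the projective space of $\ker\varphi_a(z)$. This is empty or a reduced point unless $\varphi_a(z)$, a matrix of size $(r-1)\times(r-2)$, has a kernel of dimension at least $2$. That condition has codimension $6>N$.

Near a point $z$ of $\Gamma$, choose an adapted basis, and lift the $\varphi_i$ through
$$\textstyle\bigwedge^2\mathcal O^4\oplus\mathcal O^{r-4}\longrightarrow\mathcal F .$$
This map is an isomorphism on the fibres at $z$, since the Koszul relations have coefficients in $\mathcal J$. Write $\varphi_a(\ell)=\partial\omega+s'$ accordingly, for a local generator of $\ell$. The linear map $a\mapsto(\omega,s')$ is surjective near the fibre of $\mathbf P(\mathcal E)$ over $z$. Hence $(t,\omega,s')$ is a smooth morphism to $\mathbf A^4_S\times_S\mathbf A^6_S\times_S\mathbf A^{r-4}_S$, and $\overline W$ is the inverse image of
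$$\partial\omega=0,\qquad\operatorname{Pf}\omega=0,\qquad s'=0 .$$

The scheme $\{\operatorname{Pf}\omega=0,\ \omega\ne0\}$ is smooth over $\mathbf Z$. On it, $\omega$ has constant rank $2$, so the equation $\partial\omega=0$ defines a vector bundle of rank $2$ in the variables $t$. The system above therefore defines, where $\omega\ne0$, a smooth scheme of codimension $3+(r-4)=r-1$. This proves the first assertion.

For a closed point $z\in\Gamma\cap P^*$, the pair $(\omega,s')$ runs through all linear maps
$$\mathcal E(z)\longrightarrow\textstyle\bigwedge^2k^4\oplus k^{r-4}$$
as $a$ varies. Outside a set of codimension $3$, the map $s'$ is surjective, and its kernel is a plane. On that plane, $\omega$ fails to be injective in codimension $5$, and $\operatorname{Pf}\circ\,\omega$ vanishes identically in codimension at least $2$. For all other $a$, the fibre of $\overline W$ is a subscheme of length $2$ of a projective line, and $\overline W$ is smooth along it.

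Thus the complement of $\Theta$ in $P^*\times\mathbf A^q_k$ has dimension at most
$$\max(N+q-6,\ 1+q-2)<q,$$
which is (i). Condition (ii) holds by definition.

Fibres of length at most $2$ have tangent spaces of dimension at most $1$. Away from $\Gamma$ the morphism $W\to\Theta$ is unramified. If $\Gamma$ is not empty, then $n=3$ and the part of $W_k$ above $\Gamma$ has dimension at most $1+q<n+q$. This gives (iii). ∎

**3.4. Lemma.** *Near the punctured fibre of $R$, the graph of $a^0$ lies in $\Theta$, and the pull-back of $W$ is isomorphic to $\operatorname{Spec}B$ over $\operatorname{Spec}R$.*

*Proof.* The pull-back of $\overline W$ is $Z=Z(\varphi(\ell))$. We compute it over each strict henselization $O$ of 1.2.

Suppose first that the point is not a double point, so that $B\otimes_RO=O/I$. Then (1.3.1) gives a free resolution
$$0\to E\otimes_RO\to\mathcal F_R\otimes_RO\to I\to0 .$$
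If $I=O$, the map $\varphi$ is split injective and $Z_O$ is empty. Otherwise $\varphi$ is the direct sum of an identity matrix and the column $(t_2,-t_1)$, and $Z_O$ maps isomorphically onto $\operatorname{Spec}O/I$.

At a double point, lift the two components of $m$ to $m_1,m_2\in O$. By the choice of $m$, their difference is a unit. The automorphism
$$(u,v)\longmapsto(u+vm_1,\ u+vm_2)$$
of $O^2$ turns $(1,m)$ into the natural map $O^2\to O/(t_1,t_2)\times O/(t_3,t_4)$. The resolution (1.3.1) thus becomes the direct sum of the two Koszul complexes and the identity of $O^{r-4}$. In the corresponding basis of $G\otimes_RO$,
$$\beta=(m_1-m_2)^{-1}(t_1,t_2,-t_3,-t_4,0,\dots,0),$$
so this basis is adapted. After rescaling two basis vectors of $E\otimes_RO$, we have
$$\varphi(\lambda_1,\dots,\lambda_{r-2})=\partial(\lambda_1\,e_1\wedge e_2+\lambda_2\,e_3\wedge e_4)+\lambda_3e_5+\dots+\lambda_{r-2}e_r .$$
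Hence $Z_O$ is defined in the projective line with coordinates $(\lambda_1:\lambda_2)$ by
$$\lambda_1t_1=\lambda_1t_2=\lambda_2t_3=\lambda_2t_4=\lambda_1\lambda_2=0 .$$
It is the disjoint union of $\operatorname{Spec}O/(t_1,t_2)$ and $\operatorname{Spec}O/(t_3,t_4)$. The formula also shows that $\varphi$ is injective on the fibres of $\mathcal E$ and $\mathcal F$.

In both cases the graph lies in $\Theta$, by 3.3, and $Z_O\simeq\operatorname{Spec}(B\otimes_RO)$.

It remains to glue these isomorphisms. By 1.2, near the punctured fibre, $B$ has no associated point on $V(J)$, and $R\to B$ is surjective outside $V(J)$. So the $R$-algebra $B$ has no nontrivial automorphism there, even after flat base change. Each of our isomorphisms therefore descends from $O$ to the local ring of $R$ and spreads to a neighbourhood, and the resulting isomorphisms agree on overlaps. ∎

### 3.5. Conclusion

The fibres of $\widehat\Omega_B$ have dimension $n$ on the punctured fibre, because $X-\{x\}$ is smooth. By 3.3 and 3.4, Proposition 2.1 applies and gives $\mathcal Y$ and $y$. The scheme $\mathcal Y$ is flat over $S$ at $y$, since $B$ is flat over $A$, and it is smooth at the other points of the special fibre. Being proper over the local scheme $S$, it is flat everywhere. This proves 0.4.

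For 0.5, let $\Lambda$ be $k$ in characteristic zero and the ring of Witt vectors of $k$ otherwise. Every ring $A$ as in 0.1 admits a $\Lambda$-algebra structure compatible with its residue field. By Schlessinger's theorem ([S]; see also [A]), an isolated singularity has a formal versal deformation over $\Lambda$. This is a deformation $B^u$ over a complete noetherian local $\Lambda$-algebra $A^u$, such that every deformation of $B_0$ over $A$ is isomorphic to $B^u\widehat\otimes_{A^u}A$ for some local homomorphism $A^u\to A$.

Apply 0.4 to $B^u$, and let $Y$ be the special fibre of the resulting family $\mathcal Y^u$. Then $\mathcal Y^u\otimes_{A^u}A$ is a projective deformation of $Y$, and its completed local ring at $y$ is $B^u\widehat\otimes_{A^u}A$. ∎
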